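\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hall}{\mathcal{H}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\allowdisplaybreaks

\begin{document}
\title[Hall-magnetohydrodynamics system with critical diffusion]{The local well-posedness issue of the Hall-magnetohydrodynamics system with critical magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35; 35R25; 76W05}
\keywords{Electron magnetohydrodynamics; Hall-magnetohydrodynamics; ill-posedness; Lyapunov exponent.}

\begin{abstract}
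The Hall-magnetohydrodynamics system with magnetic diffusion $\eta(-\Delta)^{\alpha}b$ is known to be locally well-posed in Sobolev spaces if $\alpha>\frac12$ and ill-posed if $\alpha<\frac12$. We settle the case $\alpha=\frac12$ for large data on $\R^n$ and $\mathbb{T}^n$, $n\in\{2,3\}$. Let $\mu$ be the maximal Lyapunov exponent of the initial magnetic field lines, and let $s>1+\frac n2$. First, the system is locally well-posed in $H^s$ near the datum if $s\mu<\eta$. Second, it is ill-posed there if $s\mu>\eta$, and the data in this regime that admit a local solution form a meager set. Third, in the $2\frac12$-dimensional case $\mu$ is determined by the X-points of the horizontal magnetic field. The same results hold for electron magnetohydrodynamics. The proofs rest on a cancellation, valid for all scalar pseudodifferential energies, that resembles the one that Rahman and Yamazaki found in the $H^2$-estimate of the Hall term.
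\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from physics and real-world applications}
On length scales below the ion inertial length, the magnetic field of a plasma is carried by the electrons rather than by the bulk flow. The Hall-magnetohydrodynamics (Hall-MHD) system of Lighthill \cite{L60} accounts for this by adding the Hall term to the induction equation. If the ions are at rest, one obtains the electron MHD system. These models are used for fast magnetic reconnection at X-points \cite{B01} and for the evolution of the fields of neutron stars \cite{GR92}.

The Hall term is quasilinear and of second order. It generates whistler waves, whose frequency can increase very quickly in a non-uniform field. Consequently, even the short-time Cauchy problem depends on the strength of the magnetic diffusion $\eta(-\Delta)^\alpha b$, and two regimes are understood.
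\begin{enumerate}
\item If $\alpha>\frac12$, the system is locally well-posed for data of any size \cite{CWW15}.
\item If $\alpha<\frac12$, it is ill-posed in Sobolev spaces of arbitrarily high order \cite{JO22}.
\end{enumerate}
The case $\alpha=\frac12$ is covered by neither result, and it is recorded as an open problem in the recent work \cite{YZ26}. We show that both behaviors occur at this exponent, and we find the threshold between them. Our findings are as follows, where $\mu$ is the largest exponential rate at which the initial field lines separate.
\begin{enumerate}[(a)]
\item If $s\mu<\eta$, the system is locally well-posed in $H^s$ with no smallness assumption (see Theorem \ref{Theorem 2.1}).
\item If $s\mu>\eta$, solutions from nearby data obey no uniform $H^s$-bound on any time interval. Generically they do not exist (see Theorem \ref{Theorem 2.2}).
\item In the $2\frac12$-dimensional ($2\frac12$-D) case, $\mu$ is the largest eigenvalue of the gradient of the horizontal field at an X-point. The vertical field and the velocity play no role (see Theorem \ref{Theorem 2.3}).
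\end{enumerate}

\subsection{Previous works}
Throughout, $\Omega$ is $\R^n$ or $\mathbb{T}^n$ with $n\in\{2,3\}$, and vector fields take values in $\R^3$. The case $n=2$ is the $2\frac12$-D one. There $\partial_3=0$, and frequencies $\xi\in\R^2$ are identified with $(\xi_1,\xi_2,0)$. We set $\Lambda\triangleq(-\Delta)^{1/2}$ and $j\triangleq\nabla\times b$. We write $\mathbb{P}$ for the Leray projection, $\langle\cdot,\cdot\rangle$ for the $L^2$-inner product, and $A\lesssim B$ for $A\le CB$. For fixed $\eta>0$ and $\nu\ge0$, the Hall-MHD system with $\alpha=\frac12$ is
\begin{subequations}\label{hall}
\begin{align}
&\partial_tu+(u\cdot\nabla)u+\nabla\pi-\nu\Delta u=(b\cdot\nabla)b,\label{hall a}\\
&\partial_tb+(u\cdot\nabla)b+\nabla\times(j\times b)+\eta\Lambda b=(b\cdot\nabla)u,\label{hall b}\\
&\nabla\cdot u=\nabla\cdot b=0,
\end{align}
\end{subequations}
with initial datum $(u^{\rm in},b^{\rm in})$. The electron MHD system is
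\begin{equation}\label{emhd}
\partial_tb+\nabla\times(j\times b)+\eta\Lambda b=0,\qquad\nabla\cdot b=0.
\end{equation}

For $\alpha=1$, weak solutions were constructed in \cite{ADFL11} and local smooth solutions in \cite{CDL14}. Chae, Wan, and Wu \cite{CWW15} reached every $\alpha>\frac12$ in $H^s(\R^n)$, $s>1+\frac n2$, without viscosity. They use
\begin{equation}\label{triple}
(y\times y')\cdot y=0\qquad\forall\,y,y'\in\R^3
\end{equation}
to reduce the Hall term to a commutator. In the $H^s$-estimate this commutator is of size $\nm{\nabla b}_{L^\infty}\nm{b}_{H^{s+1/2}}^2$. At $\alpha=\frac12$ the diffusion absorbs it only if $\nm{\nabla b}_{L^\infty}$ is small compared to $\eta$.

Without magnetic diffusion, Chae and Weng \cite{CW16} showed that smooth solutions cannot always be global. Jeong and Oh \cite{JO22} proved ill-posedness near degenerate stationary fields, such as a shear $(g(x_2),0,0)$ where $g$ has a simple zero. Their method of degenerating wave packets tolerates diffusion with any $\alpha<\frac12$. Further ill-posedness results for $\alpha<\frac12$ are due to Yang and Zhu \cite{YZ26}. In the other direction, Jeong and Oh \cite{JO24} solved the non-resistive electron MHD system for large perturbations of a uniform field under a non-trapping assumption. Diffusion of different orders on different components is studied in \cite{P26}.

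\subsection{Motivation from previous works}\label{Subsection 1.3}
Let $b_h\triangleq(b_1,b_2,0)$ and $b_v\triangleq(0,0,b_3)$. Continuing \cite{RY22}, Rahman and Yamazaki \cite[Proposition 3.1]{RY23} expanded the $H^2$-estimate of the Hall term in components and found that the worst terms cancel in pairs. In the $2\frac12$-D case they obtained
\begin{equation}\label{RY}
\int_{\R^2}\Delta\nabla\times(j\times b)\cdot\Delta b\,dx\lesssim\int_{\R^2}\big(|\nabla b_h||\nabla^3b_h|+|\nabla^2b_h|^2\big)|\nabla^2b_v|\,dx.
\end{equation}
They applied this to global regularity with anisotropic diffusion, keeping $\alpha>\frac12$ as a standing hypothesis. The feature of \eqref{RY} that matters here is that $\nabla b_v$ never appears as a coefficient. This suggests that at $\alpha=\frac12$ the diffusion has to compete with only a part of $\nabla b$.

To find the threshold we need the exact value of the terms that survive, and we need it for energies more flexible than the $H^2$-norm. We therefore compute the Hall term at the level of symbols (see Proposition \ref{Proposition 3.1}). The component of $b$ along the frequency $\xi$ plays a role similar to that of $b_h$, and exactly one term survives. It differentiates the weight of the energy along the rays of the whistler waves.

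\begin{remark}
The following heuristic explains the threshold. Whistler rays have the Hamiltonian $\pm(b\cdot\xi)|\xi|$. This is conserved, so a ray whose frequency grows has $b\cdot\xi/|\xi|\to0$. In the time $\sigma=\int|\xi|\,dt$, such a ray follows a field line and $|\xi|$ grows at most like $e^{\mu\sigma}$. The diffusion multiplies the amplitude by $e^{-\eta\sigma}$. Hence the $H^s$-norm changes by a factor of up to $e^{(s\mu-\eta)\sigma}$, in a physical time that tends to zero as the initial frequency increases.
\end{remark}

Several other ideas that we use have precedents. Ill-posedness through the growth of frequencies along rays comes from \cite{JO22}. Pseudodifferential energies adapted to rays go back to Doi \cite{D94}, and they were applied to electron MHD in \cite{JO24}. Weights obtained by averaging along a flow are standard in hyperbolic dynamics (e.g., \cite{FS11}). Lyapunov exponents govern the short-wave stability theory of the Euler equations \cite{FV91,SL03}. Finally, we control the velocity through $\nabla\times u+b$, whose equation has no Hall term, as in \cite{CW15} and \cite[Section 6]{RY23}.

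\section{Statement of main results}
Let $s>1+\frac n2$. We denote by $\HH^s$ the space of pairs $(u,b)$ of divergence-free fields in $H^s(\Omega)$, and we set $\HH^\infty\triangleq\bigcap_s\HH^s$. A \emph{solution} on $[0,T]$ is an element of $L^\infty(0,T;\HH^s)$ that satisfies \eqref{hall} in the sense of distributions, with $\pi$ eliminated by $\mathbb{P}$. As $s>2$, a solution is Lipschitz in time with values in $L^2$, so its initial value is defined.

For $(u,b)\in\HH^s$, the field $b^\sharp\triangleq(b_1,\dots,b_n)$ is bounded and divergence-free. Its Jacobian matrix $Db^\sharp$ is bounded and uniformly continuous. Thus $b^\sharp$ generates a volume-preserving $C^1$-flow $\Phi_\sigma$ on $\Omega$.

\begin{define}
The maximal Lyapunov exponent of the field lines of $b$ is
\begin{equation}\label{mu}
\mu(b)\triangleq\max\{\mu_+(b),\mu_-(b)\},\qquad\mu_\pm(b)\triangleq\lim_{\sigma\to\infty}\frac1\sigma\log\sup_{x\in\Omega}|D\Phi_{\pm\sigma}(x)|.
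\end{equation}
\end{define}
\noindent By subadditivity, these limits exist and equal the infima over $\sigma>0$. Clearly $0\le\mu(b)\le\nm{Db^\sharp}_{L^\infty}$.

\begin{theorem}\label{Theorem 2.1}
Let $s>1+\frac n2$, and let $(u^{\rm in},b^{\rm in})\in\HH^s$ satisfy
\[
s\,\mu(b^{\rm in})<\eta.
\]
Then there exist $T>0$ and a neighborhood $\mathcal{O}$ of $(u^{\rm in},b^{\rm in})$ in $\HH^s$ such that every datum in $\mathcal{O}$ has a unique solution to \eqref{hall} on $[0,T]$. This solution satisfies
\[
(u,b)\in C([0,T];\HH^s),\qquad b\in L^2(0,T;H^{s+\frac12}),
\]
and the solution map is continuous from $\mathcal{O}$ to $C([0,T];\HH^s)$.
\end{theorem}

\begin{theorem}\label{Theorem 2.2}
Let $s>1+\frac n2$.
\begin{enumerate}
\item Suppose that $(u^{\rm in},b^{\rm in})\in\HH^s$ satisfies
\[
s\,\mu(b^{\rm in})>\eta.
\]
Then for all $\epsilon,T,R>0$, some datum in $\HH^\infty$ within $\HH^s$-distance $\epsilon$ of $(u^{\rm in},b^{\rm in})$ has no solution on $[0,T]$ with $\nm{(u,b)}_{L^\infty_TH^s}\le R$.
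\item The set of data that satisfy $s\mu(b^{\rm in})>\eta$ and have a solution on $[0,T]$ for some $T>0$ is meager in $\HH^s$.
\end{enumerate}
\end{theorem}

When $n=2$, we call $x\in\Omega$ an \emph{X-point} of $b$ if $b_h(x)=0$ and $\det Db^\sharp(x)<0$.

\begin{theorem}\label{Theorem 2.3}
Let $n=2$, $s>2$, and $(u,b)\in\HH^s$. Then
\begin{equation}\label{X formula}
\mu(b)=\sup\Big\{\sqrt{-\det Db^\sharp(x)}:x\text{ is an X-point of }b\Big\},
\end{equation}
where the supremum of the empty set is $0$. Consequently, the following hold.
\begin{enumerate}
\item If $b^{\rm in}$ has no X-point, Theorem \ref{Theorem 2.1} applies for every $\eta>0$, whatever the size of the datum.
\item The data with $s\mu(b^{\rm in})>\eta$ form a non-empty open subset of $\HH^s$. A dense subset of them has no solution on any time interval.
\end{enumerate}
\end{theorem}

All three theorems also hold for \eqref{emhd}. The proofs are the same after deleting the velocity and its equation.

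\begin{remark}
\indent
\begin{enumerate}
\item Theorem \ref{Theorem 2.2} (2) has content for $n=3$ as well. If $b(x)=0$, then $D\Phi_\sigma(x)=e^{\sigma Db(x)}$, so $\mu(b)\ge|\operatorname{Re}\lambda|$ for each eigenvalue $\lambda$ of $Db(x)$. Zeros with invertible $Db(x)$ persist under $C^1$-perturbations. Hence $\{s\mu>\eta\}$ has non-empty interior, and a generic datum in this interior has no local solution.
\item Shear fields have $\mu=0$, because their flows grow only linearly. Thus, near the fields at which \cite{JO22} proves ill-posedness for $\alpha<\frac12$, the system with $\alpha=\frac12$ is well-posed in every $H^s$, $s>1+\frac n2$.
\item Higher regularity is harmful here. On $\mathbb{T}^2$, the field $b^{\rm in}=(\lambda\sin x_2,\lambda\sin x_1,b_3)$ with $\lambda>0$ and any smooth $b_3$ has $\mu=\lambda$. Near it the system is well-posed for $2<s<\eta/\lambda$ and ill-posed for $s>\max\{2,\eta/\lambda\}$.
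\end{enumerate}
\end{remark}

\begin{remark}
Two questions are left open.
\begin{enumerate}
\item We do not treat the equality $s\mu(b^{\rm in})=\eta$.
\item Non-existence in Theorem \ref{Theorem 2.2} is generic in the topology of $\HH^s$. We do not know whether a datum in $\HH^\infty$ can fail to have a local solution.
\end{enumerate}
\end{remark}

Section \ref{Section 3} contains the cancellation. Theorems \ref{Theorem 2.1}, \ref{Theorem 2.2}, and \ref{Theorem 2.3} are proved in Sections \ref{Section 4}, \ref{Section 5}, and \ref{Section 6}, respectively. The Appendix states the facts (P1)--(P4) on pseudodifferential operators that we use, and it proves an $L^2$-stability estimate.

\section{The cancellation within the Hall term}\label{Section 3}
For $\xi\ne0$ we define
\[
\theta\triangleq\frac{\xi}{|\xi|},\qquad\Pi\triangleq I-\theta\otimes\theta,\qquad Sy\triangleq i\theta\times y\quad(y\in\mathbb{C}^3).
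\]
The matrix $S$ is Hermitian, with $S^2=\Pi$ and $S=\Pi S=S\Pi$. Given a field $B$, we define
\begin{equation}
\Hall_Bw\triangleq\nabla\times((\nabla\times w)\times B),
\end{equation}
so that the Hall term is $\Hall_bb$. We also define the functions
\[
p_B\triangleq(B\cdot\xi)|\xi|,\qquad q_B\triangleq B\cdot\theta,\qquad f_B\triangleq-\theta\cdot(DB^\sharp)\theta,
\]
and the vector fields on phase space
\begin{equation}\label{XY}
Y_B\triangleq B\cdot\nabla_x-\sum_{k=1}^n(\partial_kB\cdot\xi)\partial_{\xi_k},\qquad X_B\triangleq Y_B+q_B\,\theta\cdot\nabla_x.
\end{equation}
The field $Y_B$ generates the cotangent flow
\begin{equation}\label{cotangent}
(x_\sigma,\xi_\sigma)\triangleq\big(\Phi_\sigma(x),D\Phi_\sigma(x)^{-T}\xi\big).
\end{equation}
We call the orbits of $X_B$ \emph{rays}. Let $\{a,c\}\triangleq\nabla_\xi a\cdot\nabla_xc-\nabla_xa\cdot\nabla_\xi c$. For $B\in C^1$, direct differentiation gives
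\begin{subequations}\label{identities}
\begin{gather}
\{p_B,a\}=|\xi|X_Ba,\qquad X_B\log|\xi|=Y_B\log|\xi|=f_B,\label{id a}\\
Y_B(B\cdot\xi)=0,\qquad X_Bq_B=-2f_Bq_B.\label{id b}
\end{gather}
\end{subequations}

\begin{proposition}\label{Proposition 3.1}
Let $B$ be smooth and bounded together with all its derivatives. Let $r>1$, and let $m\in S^r$ be a real scalar symbol that is even in $\xi$ and vanishes near $\xi=0$. Set $M\triangleq\Op(m)$ and $A\triangleq M^*M$.
\begin{enumerate}
\item The operator $\Hall_B$ is skew-symmetric with principal symbol $ip_BS$. Every scalar function $a(x,\xi)$ satisfies
\begin{equation}\label{cancel}
\Pi\,\{p_BS,a\}\,\Pi=\{p_B,a\}\,S.
\end{equation}
\item Every divergence-free $w\in H^\infty$ satisfies
\begin{equation}\label{linear hall}
\Big|2\langle\Hall_Bw,Aw\rangle+\big\langle\Op\big(|\xi|X_B(m^2)S\big)w,w\big\rangle\Big|\le C_{m,B}\nm{w}_{H^r}^2.
\end{equation}
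\item Every $w\in H^\infty$ satisfies
\begin{equation}\label{nonlinear hall}
|\langle\Hall_ww,Aw\rangle|\le C_m\nm{w}_{W^{1,\infty}}\nm{w}_{H^{r+\frac12}}^2.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{remark}
Take $n=2$ and $m^2=|\xi|^4$ at high frequencies. The symbol in \eqref{linear hall} is then $4|\xi|^5f_BS$. The coefficient $f_B$ involves only $\nabla B_h$, while $S$ exchanges the horizontal and vertical components of a vector orthogonal to $\xi$. This is the structure of the term $|\nabla b_h||\nabla^3b_h||\nabla^2b_v|$ in \eqref{RY}.
\end{remark}

\begin{proof}[Proof of Proposition \ref{Proposition 3.1}]
The curl is symmetric and $y\mapsto y\times B$ is skew-symmetric, so $\Hall_B$ is skew-symmetric. Its principal symbol sends $y$ to
\[
i\xi\times((i\xi\times y)\times B)=-(B\cdot\xi)\,\xi\times y=ip_BSy.
\]
Because $S$ does not depend on $x$,
\[
\{p_BS,a\}=\{p_B,a\}S+p_B\sum_{k=1}^n(\partial_ka)\,\partial_{\xi_k}S,\qquad(\partial_{\xi_k}S)y=i(\partial_{\xi_k}\theta)\times y.
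\]
The vectors $\partial_{\xi_k}\theta$ and $\Pi y$ are both orthogonal to $\theta$, so their cross product is parallel to $\theta$. Hence $\Pi(\partial_{\xi_k}S)\Pi=0$, which proves \eqref{cancel}.

For part (2), we note that $M$ preserves real-valued functions, that $A$ is symmetric, and that $\Hall_B$ is skew-symmetric. Therefore
\[
2\langle\Hall_Bw,Aw\rangle=\langle[A,\Hall_B]w,w\rangle.
\]
Since $A$ is scalar, (P1) shows that $[A,\Hall_B]$ equals $-\Op(\{p_BS,m^2\})$ up to an operator of order $2r$. Since $w=\mathbb{P}w$, we may multiply this symbol by $\Pi$ on both sides at the cost of another operator of order $2r$. Now \eqref{cancel} and \eqref{id a} give \eqref{linear hall}.

For part (3), let $y\triangleq\nabla\times w$. By \eqref{triple}, $(My\times w)\cdot My=0$, and thus
\[
\langle\Hall_ww,Aw\rangle=\langle y\times w,[\nabla\times,A]w\rangle+\langle M(y\times w)-My\times w,My\rangle.
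\]
The operator $[\nabla\times,A]$ has order $2r$. The usual product estimate and (P3) give
\[
\nm{y\times w}_{H^{r-\frac12}}+\nm{M(y\times w)-My\times w}_{H^{\frac12}}\lesssim\nm{w}_{W^{1,\infty}}\nm{w}_{H^{r+\frac12}}.
\]
Moreover,
\[
\nm{[\nabla\times,A]w}_{H^{\frac12-r}}+\nm{My}_{H^{-\frac12}}\lesssim\nm{w}_{H^{r+\frac12}}.
\]
This proves \eqref{nonlinear hall}.
\end{proof}

\section{Proof of Theorem \ref{Theorem 2.1}}\label{Section 4}
By \eqref{linear hall}, we should look for a weight that is comparable to $|\xi|$ and varies as slowly as possible along the rays.

\begin{proposition}\label{Proposition 4.1}
Let $b\in H^s$ be divergence-free, where $s>1+\frac n2$, and let $\mu'>\mu(b)$. There exist $\rho_0>0$ and a smooth function $N(x,\xi)>0$ on $\Omega\times(\R^n\setminus\{0\})$ with the following properties. It is even and homogeneous of degree one in $\xi$. On $\{|\xi|=1\}$, the function $\log N$ and all its derivatives are bounded. Finally,
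\begin{equation}\label{weight}
|X_B\log N|\le\mu'\qquad\text{whenever }\nm{B-b}_{C^1}\le\rho_0.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 4.1}]
Fix $\mu(b)<\mu_1<\mu_2<\mu_3<\mu'$. We omit the subscript $b$ from $X,Y,q$, and $f$.

First, we construct a weight adapted to $Y$. Using \eqref{cotangent}, define a symmetric matrix $\Gamma(x)$ by
\[
\xi\cdot\Gamma(x)\xi\triangleq\int_{\R}e^{-2\mu_1|\sigma|}|\xi_\sigma|^2d\sigma.
\]
Since $D\Phi_\sigma(x)^{-1}=D\Phi_{-\sigma}(\Phi_\sigma(x))$, the integral converges uniformly by \eqref{mu}. Thus $\Gamma$ is bounded, uniformly continuous, and uniformly positive definite. Moving $(x,\xi)$ along the flow only translates the kernel $e^{-2\mu_1|\sigma|}$. Hence $\Gamma$ has a derivative $\dot\Gamma$ along $\Phi_\sigma$, and
\begin{equation}\label{Gamma}
\xi\cdot\big(\dot\Gamma-Db^\sharp\,\Gamma-\Gamma(Db^\sharp)^T\big)\xi=2\mu_1\int_\R\operatorname{sgn}(\sigma)e^{-2\mu_1|\sigma|}|\xi_\sigma|^2d\sigma.
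\end{equation}
The right side is at most $2\mu_1\,\xi\cdot\Gamma\xi$ in absolute value. Also, \eqref{Gamma} shows that $\dot\Gamma$ is bounded and uniformly continuous, and $\dot\Gamma=b\cdot\nabla\Gamma$ in the sense of distributions.

Let $\varphi_\delta$ be a standard mollifier and $\Gamma_\delta\triangleq\Gamma*\varphi_\delta$. As $\nabla\cdot b=0$,
\[
(b\cdot\nabla\Gamma_\delta-\dot\Gamma*\varphi_\delta)(x)=\int(\Gamma(y)-\Gamma(x))\,(b(x)-b(y))\cdot\nabla\varphi_\delta(x-y)\,dy.
\]
This tends to zero uniformly as $\delta\to0$, because $b$ is Lipschitz and $\Gamma$ is uniformly continuous. Therefore $b\cdot\nabla\Gamma_\delta\to\dot\Gamma$ uniformly. For a small fixed $\delta$, the function $N_0\triangleq(\xi\cdot\Gamma_\delta\xi)^{1/2}$ then satisfies
\begin{equation}\label{N0}
|Y\log N_0|\le\mu_2.
\end{equation}

Second, we pass from $Y$ to $X$. These fields are close where $q$ is small, and elsewhere we can use the conservation of $q|\xi|^2$. Given $\rho>0$, choose an even function $\chi\in C_c^\infty((-\rho,\rho);[0,1])$ that equals $1$ near $0$ and satisfies $|y\chi'(y)|\le\rho$. A suitable function of $\log|y|$ has these properties. We set
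\[
\phi_0\triangleq\log\frac{N_0}{|\xi|},\qquad\ell(y)\triangleq\int_0^{|y|}\frac{1-\chi(y')}{y'}dy',\qquad\phi\triangleq\chi(q)\phi_0+\frac12\ell(q).
\]
By \eqref{id b}, $X(\ell(q))=-2f(1-\chi(q))$. Together with \eqref{XY} and \eqref{id a}, this gives
\begin{align*}
X(\log|\xi|+\phi)&=\chi(q)(f+X\phi_0)-2f\phi_0\,q\chi'(q)\\
&=\chi(q)\big(Y\log N_0+q\,\theta\cdot\nabla_x\phi_0\big)-2f\phi_0\,q\chi'(q).
\end{align*}
By \eqref{N0}, this is bounded in absolute value by $\mu_2+C\rho$, where $C$ does not depend on $\rho$. We fix $\rho$ so that $\mu_2+C\rho\le\mu_3$.

Third, $\phi$ is only $C^1$ in $x$. Let $\tilde\phi$ be defined like $\phi$, with $q$ replaced by $(b*\varphi_{\delta'})\cdot\theta$. Then $\tilde\phi$ is smooth, even, and homogeneous of degree zero in $\xi$. On $\{|\xi|=1\}$ it has bounded derivatives, and it converges to $\phi$ in $C^1$ as $\delta'\to0$. The coefficients of $X_B$ depend continuously on $B\in C^1$. Hence $N\triangleq|\xi|e^{\tilde\phi}$ satisfies \eqref{weight} if $\delta'$ and then $\rho_0$ are small enough.
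\end{proof}

We now fix $\mu'>\mu(b^{\rm in})$ and $s_1>s$ such that $s_1\mu'<\eta$, and we apply Proposition \ref{Proposition 4.1} to $b^{\rm in}$. Let $\zeta(\xi)$ be smooth and even, equal to $0$ near the origin and to $1$ for $|\xi|\ge1$. For $r\in\{s,s_1\}$ we define
\[
M_r\triangleq\Op(\zeta N^r),\qquad E_r(v,w)\triangleq\nm{M_rv}_{L^2}^2+\nm{M_rw}_{L^2}^2+\nm{v}_{L^2}^2+\nm{w}_{L^2}^2.
\]
Since $M_r$ is elliptic, $E_r$ is equivalent to $\nm{(v,w)}_{H^r}^2$.

For $\kappa\in(0,1]$, the \emph{regularized system} is \eqref{hall} with $-\kappa\Delta b$ added to the left side of \eqref{hall b}. Data in $\HH^\infty$ have $\HH^\infty$-solutions to this system, which continue as long as their $H^s$-norm is bounded (see Subsection \ref{Subsection 7.2}).

\begin{proposition}\label{Proposition 4.2}
There exist $c_0>0$ and $\delta_0\in(0,1]$, depending only on $N,\zeta,s,s_1,\mu'$, and $\eta$, with the following property. Let $(\bar u,\bar b)\in\HH^\infty$ be independent of time, with $\nm{\bar b-b^{\rm in}}_{C^1}\le\rho_0$. Let $(u,b)$ be an $\HH^\infty$-solution to the regularized system, and set $(v,w)\triangleq(u-\bar u,b-\bar b)$. Whenever $\nm{(v,w)}_{H^s}\le\delta_0$, we have
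\begin{equation}\label{apriori}
\frac{d}{dt}E_r+c_0\nm{w}_{H^{r+\frac12}}^2\le C_1(1+E_r),\qquad r\in\{s,s_1\}.
\end{equation}
The constant $C_1$ may depend on $(\bar u,\bar b)$ and $\nu$, but not on $\kappa$ or on the solution.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 4.2}]
Let $\bar\jmath\triangleq\nabla\times\bar b$. We have
\[
\Hall_bb=\Hall_{\bar b}\bar b+\Hall_{\bar b}w+\Hall_ww+(w\cdot\nabla)\bar\jmath-(\bar\jmath\cdot\nabla)w.
\]
Consequently,
\begin{subequations}\label{vw}
\begin{align}
&\partial_tv+(u\cdot\nabla)v-(b\cdot\nabla)w+\nabla\pi-\nu\Delta v=F_1,\\
&\partial_tw+((u-\bar\jmath)\cdot\nabla)w-(b\cdot\nabla)v+\Hall_{\bar b}w+\Hall_ww+\eta\Lambda w-\kappa\Delta w=F_2.
\end{align}
\end{subequations}
Here $F_1$ and $F_2$ are affine in $(v,w)$, have smooth coefficients, and contain no derivative of $(v,w)$. Thus $\nm{F_k}_{H^r}\le C_1(1+\nm{(v,w)}_{H^r})$. Testing \eqref{vw} with $(v,w)$ bounds the derivative of the $L^2$-part of $E_r$ by $C_1(1+E_r)$.

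Next, we write $M\triangleq M_r$ and $A\triangleq M^*M$, and we test \eqref{vw} with $2(Av,Aw)$. The terms $F_k$ contribute at most $C_1(1+E_r)$. We treat the others in five groups.

First, consider the transport terms. For $g\in\{u,b,\bar\jmath\}$ and $y\in\{v,w\}$, we write $[M,g\cdot\nabla]=\sum_k([M,g_k]\partial_k+g_k[M,\partial_k])$. By (P3) and $\nm{(v,w)}_{H^s}\le1$,
\[
\nm{[M,g\cdot\nabla]y}_{L^2}\lesssim\nm{g}_{W^{1,\infty}}\nm{y}_{H^r}+\nm{g}_{H^r}\nm{\nabla y}_{L^\infty}\le C_1(1+E_r)^{\frac12}.
\]
After $M$ is commuted, the transport terms cancel because $u$, $b$, and $\bar\jmath$ are divergence-free. Their total contribution is at most $C_1(1+E_r)$.

Second, $\pi=(-\Delta)^{-1}\nabla\cdot\nabla\cdot(u\otimes u-b\otimes b)$ satisfies $\nm{\pi}_{H^r}\le C_1(1+E_r)^{1/2}$. As $\nabla\cdot v=0$ and $[\partial_k,A]$ has order $2r$,
\[
|\langle\nabla\pi,Av\rangle|=\Big|\sum_k\langle\pi,[\partial_k,A]v_k\rangle\Big|\le C_1(1+E_r).
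\]

Third, $[M,\Delta]$ has order $r+1$. Hence, for $y\in\{v,w\}$,
\[
\langle\Delta y,Ay\rangle\le-\nm{\nabla My}_{L^2}^2+C\nm{y}_{H^r}\nm{My}_{H^1}\le C\nm{y}_{H^r}^2.
\]
This handles the terms with $\nu$ and $\kappa$.

Fourth, \eqref{linear hall} and (P1) give
\[
-2\langle\Hall_{\bar b}w+\eta\Lambda w,Aw\rangle\le-\operatorname{Re}\langle\Op(c)w,w\rangle+C_1\nm{w}_{H^r}^2,
\]
where $c$ is a Hermitian symbol that, for $|\xi|\ge1$, equals
\[
c=2|\xi|N^{2r}\big(\eta I-r(X_{\bar b}\log N)S\big).
\]
By \eqref{weight} and $|S|=1$, we have $c\ge2(\eta-s_1\mu')|\xi|N^{2r}I\ge4c_0|\xi|^{2r+1}I$, with $c_0>0$ independent of $\bar b$. By (P2), this group contributes at most $-2c_0\nm{w}_{H^{r+1/2}}^2+C_1E_r$.

Fifth, \eqref{nonlinear hall} and the Sobolev embedding give
\[
2|\langle\Hall_ww,Aw\rangle|\le C_0\nm{w}_{H^s}\nm{w}_{H^{r+\frac12}}^2,
\]
with $C_0$ independent of $(\bar u,\bar b)$. The choice $\delta_0\triangleq\min\{1,c_0/C_0\}$ proves \eqref{apriori}.
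\end{proof}

We can now conclude. Choose $\delta_1>0$ such that $\nm{(v,w)}_{H^s}<\delta_1$ implies $E_s\le\delta_2$, where $\delta_2$ is such that $E_s\le2\delta_2$ implies $\nm{(v,w)}_{H^s}\le\delta_0/2$. These numbers do not depend on $(\bar u,\bar b)$. We then let $(\bar u,\bar b)$ be a Fourier truncation of $(u^{\rm in},b^{\rm in})$ with
\[
\nm{(u^{\rm in}-\bar u,b^{\rm in}-\bar b)}_{H^s}<\delta_1,\qquad\nm{b^{\rm in}-\bar b}_{C^1}\le\rho_0.
\]
Let $\mathcal{O}$ be the open ball in $\HH^s$ with center $(\bar u,\bar b)$ and radius $\delta_1$. Choose $T>0$ with $(1+\delta_2)e^{C_1T}\le1+2\delta_2$.

Let $Z_0\in\mathcal{O}\cap\HH^\infty$. By \eqref{apriori}, Gronwall's inequality, and a continuity argument, the regularized solution $Z=(u,b)$ exists on $[0,T]$ and satisfies
\begin{equation}\label{tame}
\nm{Z}_{L^\infty_TH^s}+\nm{b}_{L^2_TH^{s+\frac12}}\le C,\qquad\nm{Z}_{L^\infty_TH^{s_1}}\le C(1+\nm{Z_0}_{H^{s_1}}),
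\end{equation}
uniformly in $\kappa$ and $Z_0$. We regard $\kappa\Delta b$ as an error of size $O(\kappa)$ in $L^2$. Proposition \ref{Proposition 7.1} then shows that these solutions converge in $C([0,T];L^2)$ as $\kappa\to0$. By interpolation, the limit belongs to $C([0,T];\HH^s)$, solves \eqref{hall}, and satisfies \eqref{tame}.

For general $Z_0\in\mathcal{O}$, we use the nonlinear interpolation argument of \cite{ABITZ24}. Let $P_k$ be the Fourier projection onto $\{|\xi|\le2^k\}$. For large $k$ it fixes $(\bar u,\bar b)$, so it maps $\mathcal{O}$ into $\mathcal{O}\cap\HH^\infty$. Let $Z^k$ be the solution with datum $P_kZ_0$, and set
\[
\gamma_k\triangleq2^{-k(s_1-s)}\big(1+\nm{P_{k+1}Z_0}_{H^{s_1}}\big).
\]
The map $Z_0\mapsto(\gamma_k)_k$ is Lipschitz from $\HH^s$ to $\ell^2$. Proposition \ref{Proposition 7.1} and \eqref{tame} give
\[
\nm{Z^{k+1}-Z^k}_{L^\infty_TL^2}\lesssim2^{-ks}\gamma_k,\qquad\nm{Z^{k+1}-Z^k}_{L^\infty_TH^{s_1}}\lesssim2^{k(s_1-s)}\gamma_k.
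\]
Hence the $l$-th dyadic block of $Z^{k+1}-Z^k$ has $H^s$-norm at most $C\gamma_k\min\{2^{(l-k)s},2^{(k-l)(s_1-s)}\}$. Young's inequality for sequences yields
\begin{equation}\label{tail}
\nm{Z^{k'}-Z^k}_{L^\infty_TH^s}^2\lesssim\sum_{l\ge k}\gamma_l^2\qquad(k'>k).
\end{equation}
Thus $Z^k$ converges in $C([0,T];\HH^s)$ to a solution with datum $Z_0$, and this solution satisfies the first bound in \eqref{tame}.

For fixed $k$, the map $Z_0\mapsto Z^k$ is continuous into $C([0,T];\HH^s)$ by Proposition \ref{Proposition 7.1}, \eqref{tame}, and interpolation. The right side of \eqref{tail} tends to zero uniformly on compact subsets of $\mathcal{O}$. Hence the limit depends continuously on $Z_0$. Uniqueness follows from Proposition \ref{Proposition 7.1}. This proves Theorem \ref{Theorem 2.1}.

\section{Proof of Theorem \ref{Theorem 2.2}}\label{Section 5}
The map $(u,b)(t,x)\mapsto(-u,b)(t,-x)$ preserves \eqref{hall} and exchanges $\mu_+$ with $\mu_-$. In proving part (1), we may therefore assume that
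\[
\mu\triangleq\mu(b^{\rm in})=\mu_-(b^{\rm in}).
\]
We fix $\delta\in(0,\mu)$ such that
\begin{equation}\label{gain}
\gamma\triangleq s(\mu-\delta)-\eta>0.
\end{equation}

We first find a ray whose frequency grows at nearly the rate $\mu$. We require $p_B\neq0$ on it, so that the two polarizations of the whistler waves can be separated.

\begin{proposition}\label{Proposition 5.1}
For all $\sigma_*,\epsilon>0$, there exist a divergence-free $B_0\in H^\infty$ with $\nm{B_0-b^{\rm in}}_{H^s}<\epsilon$ and a ray $(x(\sigma),\xi(\sigma))$ of $X_{B_0}$ such that
\begin{equation}\label{ray}
|\xi(0)|=1,\qquad p_{B_0}(x(0),\xi(0))\ne0,\qquad|\xi(\sigma_*)|\ge\tfrac12e^{(\mu-\delta)\sigma_*}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 5.1}]
Write $b\triangleq b^{\rm in}$ and $K\triangleq\nm{Db^\sharp}_{L^\infty}$, and let $m$ be a large integer. The limit in \eqref{mu} is an infimum. Hence some orbit \eqref{cotangent} with $|\xi|=1$ has the property that $a_k\triangleq\log|\xi_{k\sigma_*}|$ satisfies
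\[
a_0=0,\qquad a_m\ge\mu m\sigma_*-1,\qquad|a_{k+1}-a_k|\le K\sigma_*.
\]
Let $k_0$ be the last index in $\{0,\dots,m\}$ with $a_{k_0}\le\delta m\sigma_*/2$. For large $m$ we have $k_0<m$ and $a_m-a_{k_0+1}\ge(\mu-\delta)m\sigma_*$. Therefore some $k\in(k_0,m)$ satisfies
\[
a_{k+1}-a_k\ge(\mu-\delta)\sigma_*,\qquad a_k>\delta m\sigma_*/2.
\]
By \eqref{id b}, $b\cdot\xi$ is constant on the orbit, so $|q_b|\le\nm{b}_{L^\infty}e^{-a_k}$ at the time $k\sigma_*$. We restart the orbit at this time and normalize $\xi$. As $m$ is arbitrary, for every $\rho\in(0,1)$ we obtain an orbit of $Y_b$ with
\begin{equation}\label{segment}
|\xi_0|=1,\qquad|b(x_0)\cdot\xi_0|\le\rho,\qquad|\xi_{\sigma_*}|\ge e^{(\mu-\delta)\sigma_*}.
\end{equation}

Choose a divergence-free $B_0\in H^\infty$ with $\nm{B_0-b}_{H^s}<\epsilon$ and $\nm{B_0-b}_{C^1}<\rho$. After adding a small smooth divergence-free field if necessary, we have $B_0(x_0)\cdot\xi_0\ne0$. Consider the ray of $X_{B_0}$ from $(x_0,\xi_0)$. On it, $|q_{B_0}|\lesssim\rho e^{2(K+1)\sigma_*}$ for $0\le\sigma\le\sigma_*$ by \eqref{id b}. Thus $x'(\sigma)=b^\sharp(x(\sigma))+O(\rho)$, and Gronwall's inequality gives $x(\sigma)-x_\sigma=O(\rho)$.

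Since $Db^\sharp$ is uniformly continuous, $DB_0^\sharp(x(\sigma))-Db^\sharp(x_\sigma)\to0$ as $\rho\to0$, uniformly in the starting point. These two matrices are the coefficients of the linear equations for $\xi(\sigma)$ and $\xi_\sigma$. Hence $\xi(\sigma_*)-\xi_{\sigma_*}\to0$, and \eqref{ray} follows from \eqref{segment} for small $\rho$.
\end{proof}

Suppose that part (1) fails for some $\epsilon,T,R$. That is, every datum in $\HH^\infty$ within distance $\epsilon$ of $(u^{\rm in},b^{\rm in})$ has a solution on $[0,T]$ bounded by $R$ in $H^s$. Let $\sigma_*>0$ be arbitrary. We will derive an inequality that is false for large $\sigma_*$.

Choose $(U_0,B_0)\in\HH^\infty$ within distance $\epsilon/2$ of $(u^{\rm in},b^{\rm in})$, with $B_0$ as in Proposition \ref{Proposition 5.1}. Write $p\triangleq p_{B_0}$ and $(x_0,\xi_0)\triangleq(x(0),\xi(0))$. By \eqref{id a}, in the time $\tau=\int_0^\sigma|\xi(\sigma')|^{-1}d\sigma'$ the ray is an orbit of the Hamiltonian flow $\Psi_\tau$ of $p$. Let $\tau_*$ be the value of $\tau$ at $\sigma=\sigma_*$. There is a neighborhood $\mathcal{V}$ of $(x_0,\xi_0)$, contained in $\{|\xi-\xi_0|<1\}$, whose orbits exist on $[0,\tau_*]$ and satisfy
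\begin{equation}\label{tube}
p\ne0,\qquad\int_0^{\tau_*}|\xi|\,d\tau\le\sigma_*+1,\qquad|\xi|\big|_{\tau=\tau_*}\ge\tfrac14e^{(\mu-\delta)\sigma_*}.
\end{equation}
Choose $a_0\in C_c^\infty(\mathcal{V};[0,1])$ equal to $1$ near $(x_0,\xi_0)$. Then choose a real $\psi\in C_c^\infty$, supported in a small ball around $x_0$, with $\nm{\psi}_{L^2}=\epsilon/2$ and $a_0(\cdot,\xi_0)=1$ on $\operatorname{supp}\psi$. Let $\mathbf{e}\in\mathbb{C}^3$ be a unit vector with $S(\xi_0)\mathbf{e}=\mathbf{e}$; it satisfies $\sum_k\mathbf{e}_k^2=0$. For small $h>0$ we define
\begin{equation}\label{packet}
w^{\rm in}\triangleq h^{s+1}\nabla\times\operatorname{Re}\big(e^{ix\cdot\xi_0/h}\psi\mathbf{e}\big).
\end{equation}
On the torus, the phase is defined by a local coordinate on $\operatorname{supp}\psi$. Then $\nm{w^{\rm in}}_{L^2}\lesssim h^s$, and $\nm{w^{\rm in}}_{H^s}\to\epsilon/(2\sqrt2)$ as $h\to0$. By assumption, the datum $(U_0,B_0+w^{\rm in})$ has a solution $(u,b)$ bounded by $R$. Until the end of the argument, implicit constants may depend on everything except $h$.

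We do not know that $(U_0,B_0)$ has a smooth solution, so we compare $(u,b)$ with a Taylor polynomial. After applying $\mathbb{P}$, the system \eqref{hall} reads $\partial_tZ=\mathcal{F}(Z)$ for a quadratic polynomial map $\mathcal{F}$ on $\HH^\infty$. Fix an integer $d\ge s+1$. Matching powers of $t$ gives a polynomial $(U,B)(t)$ with coefficients in $\HH^\infty$ that starts at $(U_0,B_0)$. It solves \eqref{hall} up to an error $O(t^d)$ in every Sobolev norm. We set $J\triangleq\nabla\times B$ and
\[
(v,w)\triangleq(u-U,b-B),\qquad W(\tau)\triangleq h^{-s}w(h\tau),\qquad0\le\tau\le\tau_*.
\]
With $U,B,J$ evaluated at $t=h\tau$, we also set
\[
Q\triangleq h^2\Hall_B,\qquad L\triangleq h(U-J)\cdot\nabla+\eta h\Lambda.
\]

\begin{proposition}\label{Proposition 5.2}
The field $W$ is divergence-free and satisfies
\begin{equation}\label{W}
\partial_\tau W+h^{-1}QW+LW=G.
\end{equation}
Uniformly in $\tau\in[0,\tau_*]$, we have $\nm{W}_{L^2}+\nm{(1-h^2\Delta)^{-1}G}_{L^2}\lesssim1$, and
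\begin{equation}\label{G}
\lim_{h\to0}\nm{\chi(hD)G}_{L^2}=0\qquad\forall\,\chi\in C_c^\infty(\R^n\setminus\{0\}).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 5.2}]
Let $0\le t\le h\tau_*$. We have $\nm{(v,w)}_{H^s}\lesssim1$. Proposition \ref{Proposition 7.1} and then the Gagliardo--Nirenberg inequality give
\begin{equation}\label{small}
\nm{(v,w)}_{L^2}\lesssim h^s,\qquad\nm{(v,w)}_{L^\infty}\lesssim h^{s-\frac n2}=o(h).
\end{equation}
Subtracting the two induction equations gives \eqref{W} with $G=h^{1-s}g$, where
\begin{equation}\label{g}
\begin{split}
g\triangleq{}&(B\cdot\nabla)v-(v\cdot\nabla)B+(w\cdot\nabla)(U-J)\\
&+\nabla\times(v\times w)-\nabla\times\nabla\cdot(w\otimes w)+O(h^d).
\end{split}
\end{equation}
The bound on $(1-h^2\Delta)^{-1}G$ follows from \eqref{small}. Let $\chi_h\triangleq\chi(hD)$; it suffices to consider real and even $\chi$. By \eqref{small},
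\[
\nm{\chi_h\nabla\times\nabla\cdot(w\otimes w)}_{L^2}\lesssim h^{-2}\nm{w}_{L^\infty}\nm{w}_{L^2}=o(h^{s-1}).
\]
The other terms of $\chi_hg$ are $O(h^s)$, except possibly $\chi_h(B\cdot\nabla)v$. For a divergence-free Lipschitz field $y$, the kernel of the commutator shows that
\begin{equation}\label{friedrichs}
\nm{[\chi_h,y\cdot\nabla]v}_{L^2}\lesssim\nm{\nabla y}_{L^\infty}\nm{v}_{L^2}.
\end{equation}
Thus \eqref{G} will follow once we show that
\begin{equation}\label{v small}
\nm{\chi_hv}_{L^2}\lesssim h^{s+\frac12}.
\end{equation}

For this purpose we eliminate the Hall term. Let $\mathcal{C}\triangleq\chi_h\Lambda^{-2}\nabla\times$. Then $\mathcal{C}\,\nabla\times=\chi_h\mathbb{P}$, and
\[
\nm{\mathcal{C}w}_{L^2}\lesssim h\nm{w}_{L^2},\qquad\nm{\nabla\mathcal{C}w}_{L^2}\lesssim\nm{w}_{L^2}.
\]
With $F\triangleq j\times b-J\times B$, the differences satisfy
\begin{align*}
&\partial_tv+\mathbb{P}\big((u\cdot\nabla)v+(v\cdot\nabla)U\big)-\nu\Delta v=\mathbb{P}F+O(h^d),\\
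&\partial_tw+\nabla\times F+\eta\Lambda w=\nabla\times(v\times b+U\times w)+O(h^d).
\end{align*}
Hence $F$ cancels in the equation of the divergence-free field $z\triangleq\chi_hv+\mathcal{C}w$. Using \eqref{small} and \eqref{friedrichs}, we find
\[
\partial_tz+\mathbb{P}(u\cdot\nabla)z-\nu\Delta z=-\nu\Delta\mathcal{C}w+O_{L^2}(h^s).
\]
We test this with $z$. Since $\nm{z}_{L^2}\lesssim h^s$, we obtain
\[
\frac{d}{dt}\nm{z}_{L^2}^2\lesssim\nu\nm{\nabla\mathcal{C}w}_{L^2}^2+h^s\nm{z}_{L^2}\lesssim h^{2s}.
\]
As $\nm{z(0)}_{L^2}\lesssim h^{s+1}$ and $t\le h\tau_*$, it follows that $\nm{z}_{L^2}\lesssim h^{s+1/2}$. This proves \eqref{v small}.
\end{proof}

Define $a(\tau,x,\xi)$ for $\tau\in[0,\tau_*]$ by
\begin{equation}\label{transport}
\partial_\tau a+\{p,a\}=2\eta|\xi|a,\qquad a|_{\tau=0}=a_0.
\end{equation}
In other words, $a_0$ is transported by $\Psi_\tau$ and multiplied by $\exp(2\eta\int_0^\tau|\xi|\,d\tau')$. By \eqref{tube}, $a$ is compactly supported in $\{p\ne0\}$. We may therefore define
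\begin{equation}\label{observable}
\mathcal{A}\triangleq\Op_h(a)-i\Op_h(a/p)\,Q.
\end{equation}
The semiclassical principal symbol of $Q$ is $ipS$, because $B(h\tau)=B_0+O(h)$. Hence that of $\mathcal{A}$ is $a(I+S)$, so $\mathcal{A}$ selects one polarization. We use $Q$ itself in \eqref{observable} so that only commutators with scalar operators will occur.

\begin{proposition}\label{Proposition 5.3}
As $h\to0$,
\[
\langle\mathcal{A}W,W\rangle\big|_{\tau=\tau_*}=\langle\mathcal{A}W,W\rangle\big|_{\tau=0}+o(1).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 5.3}]
By \eqref{W} and the skew-symmetry of $Q$,
\begin{equation}\label{derivative}
\begin{split}
\frac{d}{d\tau}\langle\mathcal{A}W,W\rangle={}&\big\langle\big(\partial_\tau\mathcal{A}-h^{-1}[\mathcal{A},Q]-\mathcal{A}L-L^*\mathcal{A}\big)W,W\big\rangle\\
&+\langle\mathcal{A}G,W\rangle+\langle\mathcal{A}W,G\rangle.
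\end{split}
\end{equation}
Choose $\chi\in C_c^\infty(\R^n\setminus\{0\})$ equal to $1$ near the $\xi$-support of $a$. By (P4), $\mathcal{A}-\chi(hD)\mathcal{A}\chi(hD)$ is a smoothing operator of size $O(h^\infty)$. Thus the last two terms of \eqref{derivative} are $o(1)$ by Proposition \ref{Proposition 5.2}.

We compute the remaining operators by (P4), up to errors $O(h)$ on $L^2$. Since $\partial_\tau B(h\tau)=O(h)$, the symbol of $\partial_\tau\mathcal{A}$ is $(\partial_\tau a)(I+S)$. The symbol of $L$ is $i(U_0-J(0))\cdot\xi+\eta|\xi|$, which is scalar and smooth on the support of $a$. Hence $\mathcal{A}L+L^*\mathcal{A}$ has the symbol $2\eta|\xi|a(I+S)$. Finally,
\[
-h^{-1}[\mathcal{A},Q]=-h^{-1}[\Op_h(a),Q]+ih^{-1}[\Op_h(a/p),Q]\,Q
\]
has the symbol $\{pS,a\}+\{pS,a/p\}\,pS$.

Because $W=\mathbb{P}W$, we may multiply each of these symbols by $\Pi$ on both sides. By \eqref{cancel}, $S=\Pi S$, and $\{p,a/p\}=\{p,a\}/p$,
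\[
\Pi\big(\{pS,a\}+\{pS,a/p\}\,pS\big)\Pi=\{p,a\}(S+\Pi).
\]
The total symbol in the first line of \eqref{derivative} is therefore
\[
\big(\partial_\tau a+\{p,a\}-2\eta|\xi|a\big)(\Pi+S),
\]
which vanishes by \eqref{transport}. Hence \eqref{derivative} is $o(1)$ uniformly in $\tau$, and we integrate over $[0,\tau_*]$.
\end{proof}

It remains to evaluate both sides of Proposition \ref{Proposition 5.3}. By \eqref{packet} and $i\xi_0\times\mathbf{e}=\mathbf{e}$,
\[
W(0)=\operatorname{Re}\big(e^{ix\cdot\xi_0/h}\psi\mathbf{e}\big)+O_{L^2}(h).
\]
We have $a_0(\cdot,\xi_0)=1$ on $\operatorname{supp}\psi$ and $a_0(\cdot,-\xi_0)=0$. Hence $\mathcal{A}W|_{\tau=0}=e^{ix\cdot\xi_0/h}\psi\mathbf{e}+O_{L^2}(h)$, and
\begin{equation}\label{initial}
\lim_{h\to0}\langle\mathcal{A}W,W\rangle\big|_{\tau=0}=\tfrac12\nm{\psi}_{L^2}^2=\frac{\epsilon^2}{8}.
\end{equation}

At $\tau=\tau_*$ we use $(h\Lambda)^sW=\Lambda^sb-\Lambda^sB$. The smooth field $B$ is $O(h^\infty)$ at frequencies comparable to $1/h$. Therefore
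\[
\langle\mathcal{A}W,W\rangle\big|_{\tau=\tau_*}=\big\langle\Op_h\big(|\xi|^{-2s}a(\tau_*)(I+S)\big)\Lambda^sb,\Lambda^sb\big\rangle+o(1),
\]
where $b$ is evaluated at $t=h\tau_*$. By \eqref{tube} and \eqref{gain},
\[
\sup|\xi|^{-2s}a(\tau_*)\le4^{2s}e^{-2s(\mu-\delta)\sigma_*}e^{2\eta(\sigma_*+1)}=4^{2s}e^{2\eta}e^{-2\gamma\sigma_*}.
\]
We now apply the norm bound in (P4) together with $\nm{\Lambda^sb}_{L^2}\le R$, and we let $h\to0$. Proposition \ref{Proposition 5.3} and \eqref{initial} give
\[
\frac{\epsilon^2}{8}\le C(n,s,\eta)\,R^2e^{-2\gamma\sigma_*}.
\]
The constant does not depend on $\sigma_*$, so this is false for large $\sigma_*$. Part (1) is proved.

For part (2), let $\mathcal{G}_k$ be the set of data that have a solution on $[0,1/k]$ bounded by $k$ in $H^s$. Suppose that data in $\mathcal{G}_k$ converge in $\HH^s$. By Proposition \ref{Proposition 7.1} and interpolation, their solutions converge in $C([0,1/k];H^r)$ for every $r<s$. The limit is a solution bounded by $k$ in $H^s$, so $\mathcal{G}_k$ is closed. By part (1), no datum with $s\mu(b^{\rm in})>\eta$ is an interior point of $\mathcal{G}_k$. The set in part (2) is therefore contained in $\bigcup_k\partial\mathcal{G}_k$, which is a countable union of closed nowhere dense sets. This proves Theorem \ref{Theorem 2.2}.

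\section{Proof of Theorem \ref{Theorem 2.3}}\label{Section 6}
The relation between Lyapunov exponents and hyperbolic stagnation points of planar flows is familiar from the study of the Euler equations (e.g., \cite{SL03}). We include a proof that covers $C^1$-fields and both domains.

At an X-point $x$, the trace-free matrix $Db^\sharp(x)$ has the eigenvalues $\pm\sqrt{-\det Db^\sharp(x)}$, and $D\Phi_\sigma(x)=e^{\sigma Db^\sharp(x)}$. This proves the inequality $\ge$ in \eqref{X formula}.

For the converse, we may assume that $\mu\triangleq\mu(b)>0$. A $2\times2$ matrix of determinant one has the same norm as its inverse, so $\mu_+=\mu_-$. Hence for every $m\in\mathbb{N}$ there is an orbit \eqref{cotangent} with $|\xi|=1$ and $\log|\xi_m|\ge\mu m-1$. Let $\mathfrak{m}_m$ be the probability measure on $\Omega\times\mathbb{S}^1$ obtained by averaging over $(x_\sigma,\xi_\sigma/|\xi_\sigma|)$, $0\le\sigma\le m$. By \eqref{id a},
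\[
\int f_b\,d\mathfrak{m}_m\ge\mu-\frac1m.
\]
The function $f_b$ is continuous, and it vanishes at infinity if $\Omega=\R^2$. A vague limit $\mathfrak{m}$ of a subsequence is therefore an invariant measure of mass at most one with $\int f_b\,d\mathfrak{m}\ge\mu$. By Birkhoff's ergodic theorem and Poincar\'e's recurrence theorem, there is a recurrent point $(x,\xi)\in\Omega\times\mathbb{S}^1$ such that
\begin{equation}\label{birkhoff}
\lim_{\sigma\to\infty}\frac1\sigma\log|\xi_\sigma|\ge\mu.
\end{equation}
Since $b\cdot\xi$ is constant on its orbit, $q_b$ tends to zero along the orbit. Recurrence then forces $b(x)\cdot\xi=0$.

Suppose that $b_h(x)\ne0$. Then $\xi=c\,b^\perp(x)$ for some $c\in\R$, where $b^\perp\triangleq(-b_2,b_1)$. As $Db^\sharp$ is trace-free, $b^\perp(x_\sigma)$ solves the same linear equation as $\xi_\sigma$. Thus $\xi_\sigma=c\,b^\perp(x_\sigma)$ is bounded, contradicting \eqref{birkhoff}.

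Hence $b_h(x)=0$ and $\xi_\sigma=e^{-\sigma Db^\sharp(x)^T}\xi$. Now \eqref{birkhoff} implies $\det Db^\sharp(x)\le-\mu^2$, which proves \eqref{X formula}.

Consequence (1) is immediate. For (2), X-points and their determinants vary continuously under $C^1$-perturbations by the implicit function theorem. Thus the set $\{s\mu>\eta\}$ is open. It contains all large multiples of any datum with an X-point. The last assertion follows from Theorem \ref{Theorem 2.2} (2) and Baire's theorem. This proves Theorem \ref{Theorem 2.3}.

\section{Appendix}
\subsection{Facts on pseudodifferential operators}
Let $S^m$ be the class of scalar or matrix symbols with $|\partial_x^\beta\partial_\xi^{\beta'}a|\le C_{\beta,\beta'}(1+|\xi|)^{m-|\beta'|}$, periodic in $x$ if $\Omega=\mathbb{T}^n$. We write $\Op(a)\triangleq a(x,D)$ and $\Op_h(a)\triangleq a(x,hD)$, where $D\triangleq-i\nabla$. We use the following standard results. For (P1)--(P2) see \cite[Chapter 0]{T91}. The estimate (P3) is the extension of the Kato--Ponce inequality \cite{KP88} in \cite[Section 3.6]{T91}. For (P4) see \cite[Chapters 4 and 5]{Z12}.

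\begin{enumerate}[(P1)]
\item Let $a\in S^m$ and $c\in S^{m'}$. Then $\Op(a)$ maps $H^{r+m}$ to $H^r$ for all $r$. The operators $\Op(a)\Op(c)-\Op(ac)$ and $\Op(a)^*-\Op(a^*)$ have orders $m+m'-1$ and $m-1$, respectively. If $a$ is scalar, then $[\Op(a),\Op(c)]+i\Op(\{a,c\})$ has order $m+m'-2$. If $a$ is elliptic and $m>0$, then $\nm{w}_{H^m}\lesssim\nm{\Op(a)w}_{L^2}+\nm{w}_{L^2}$.
\item If $c\in S^{2m}$ is Hermitian and $c\ge c_*|\xi|^{2m}I$ for large $|\xi|$, where $c_*>0$, then
\[
\operatorname{Re}\langle\Op(c)w,w\rangle\ge\frac{c_*}{2}\nm{w}_{H^m}^2-C\nm{w}_{H^{m-\frac12}}^2.
\]
\item If $a\in S^m$ is scalar, $m>0$, and $r\ge0$, then
\[
\nm{[\Op(a),g]y}_{H^r}\lesssim\nm{g}_{W^{1,\infty}}\nm{y}_{H^{m-1+r}}+\nm{g}_{H^{m+r}}\nm{y}_{L^\infty}.
\]
\item Let $a$ be smooth and compactly supported, and let $c\in S^m$. In the operator norm on $L^2$,
\begin{gather*}
\Op_h(a)\Op_h(c)=\Op_h(ac)+O(h),\qquad\Op_h(c)\Op_h(a)=\Op_h(ca)+O(h),\\
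\nm{\Op_h(a)}\le C_n\sup|a|+o(1).
\end{gather*}
If $a$ is scalar, then $[\Op_h(a),\Op_h(c)]=-ih\Op_h(\{a,c\})+O(h^2)$. If $a$ and $c$ have disjoint supports, both products are $O(h^\infty)$. These error bounds persist after composing on either side with powers of $1-h^2\Delta$.
\end{enumerate}
The multipliers $\Lambda$ and $\mathbb{P}$ are not smooth at $\xi=0$. We always split off their low-frequency parts. These are bounded smoothing operators, and in Section \ref{Section 5} they contribute $O(h^\infty)$ because the symbols there vanish near $\xi=0$.

\subsection{Stability in $L^2$ and the regularized system}\label{Subsection 7.2}

\begin{proposition}\label{Proposition 7.1}
Let $s>1+\frac n2$. Suppose that $(u,b)$ and $(U,B)$ are bounded by $R$ in $L^\infty(0,T;\HH^s)$, and that they solve \eqref{hall} up to errors whose difference is $e\in L^1(0,T;L^2)$. Then $(v,w)\triangleq(u-U,b-B)$ satisfies
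\[
\nm{(v,w)(t)}_{L^2}\le e^{Ct}\Big(\nm{(v,w)(0)}_{L^2}+\int_0^t\nm{e}_{L^2}\,dt'\Big),
\]
where $C$ depends only on $n,s,\eta$, and $R$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition 7.1}]
Since $s>2$, every term of the equations belongs to $L^2$, and we may test their difference with $(v,w)$. The MHD nonlinearities contribute at most $C\nm{(v,w)}_{L^2}^2$. With $J\triangleq\nabla\times B$, the difference of the Hall terms is
\[
\Hall_bw-(J\cdot\nabla)w+(w\cdot\nabla)J.
\]
The first two terms are orthogonal to $w$. Since $s-2>\frac n2-1$, we have $H^{s-2}\hookrightarrow L^\rho$ for some finite $\rho>n$. As $\frac{n}{2\rho}<\frac12$, H\"older's, Sobolev's, and Young's inequalities give
\[
|\langle(w\cdot\nabla)J,w\rangle|\le\nm{\nabla J}_{L^\rho}\nm{w}_{L^{\frac{2\rho}{\rho-1}}}^2\lesssim R\nm{w}_{H^{\frac{n}{2\rho}}}^2.
\]
The right side, with its constant, is at most $\eta\nm{\Lambda^{1/2}w}_{L^2}^2+C\nm{w}_{L^2}^2$. The diffusion absorbs the first of these terms, and Gronwall's inequality finishes the proof.
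\end{proof}

Finally, we justify the statement about the regularized system in Section \ref{Section 4}. By \eqref{triple} and (P3), the Hall term contributes at most $C\nm{b}_{W^{1,\infty}}\nm{b}_{H^r}\nm{\nabla b}_{H^r}$ to the standard $H^r$-estimate. After using the diffusion $-\kappa\Delta b$, we obtain
\[
\frac{d}{dt}\nm{(u,b)}_{H^r}^2\le C_{r,\kappa}\big(1+\nm{(u,b)}_{W^{1,\infty}}^2\big)\nm{(u,b)}_{H^r}^2\qquad\forall\,r\ge s.
\]
The same estimate holds for the Fourier truncations of the system. As in \cite{CDL14}, it yields a local solution in $\HH^\infty$ for every datum in $\HH^\infty$. Since $H^s\hookrightarrow W^{1,\infty}$, it also shows that this solution continues as long as its $H^s$-norm stays bounded.

\begin{thebibliography}{99}

\bibitem{ADFL11} M. Acheritogaray, P. Degond, A. Frouvelle, and J.-G. Liu, \emph{Kinetic formulation and global existence for the Hall-magneto-hydrodynamics system}, Kinet. Relat. Models \textbf{4} (2011), 901--918.

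\bibitem{ABITZ24} T. Alazard, N. Burq, M. Ifrim, D. Tataru, and C. Zuily, \emph{Nonlinear interpolation and the flow map for quasilinear equations}, arXiv preprint (2024).

\bibitem{B01} J. Birn et al., \emph{Geospace Environmental Modeling (GEM) magnetic reconnection challenge}, J. Geophys. Res. \textbf{106} (2001), 3715--3719.

\bibitem{CDL14} D. Chae, P. Degond, and J.-G. Liu, \emph{Well-posedness for Hall-magnetohydrodynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{31} (2014), 555--565.

\bibitem{CWW15} D. Chae, R. Wan, and J. Wu, \emph{Local well-posedness for the Hall-MHD equations with fractional magnetic diffusion}, J. Math. Fluid Mech. \textbf{17} (2015), 627--638.

\bibitem{CW16} D. Chae and S. Weng, \emph{Singularity formation for the incompressible Hall-MHD equations without resistivity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 1009--1022.

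\bibitem{CW15} D. Chae and J. Wolf, \emph{On partial regularity for the steady Hall magnetohydrodynamics system}, Comm. Math. Phys. \textbf{339} (2015), 1147--1166.

\bibitem{D94} S. Doi, \emph{On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions}, J. Math. Kyoto Univ. \textbf{34} (1994), 319--328.

\bibitem{FS11} F. Faure and J. Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. \textbf{308} (2011), 325--364.

\bibitem{FV91} S. Friedlander and M. M. Vishik, \emph{Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett. \textbf{66} (1991), 2204--2206.

\bibitem{GR92} P. Goldreich and A. Reisenegger, \emph{Magnetic field decay in isolated neutron stars}, Astrophys. J. \textbf{395} (1992), 250--258.

\bibitem{JO22} I.-J. Jeong and S.-J. Oh, \emph{On the Cauchy problem for the Hall and electron magnetohydrodynamic equations without resistivity I: illposedness near degenerate stationary solutions}, Ann. PDE \textbf{8} (2022), Paper No. 15.

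\bibitem{JO24} I.-J. Jeong and S.-J. Oh, \emph{Wellposedness of the electron MHD without resistivity for large perturbations of the uniform magnetic field}, arXiv preprint (2024).

\bibitem{KP88} T. Kato and G. Ponce, \emph{Commutator estimates and the Euler and Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{41} (1988), 891--907.

\bibitem{L60} M. J. Lighthill, \emph{Studies on magneto-hydrodynamic waves and other anisotropic wave motions}, Philos. Trans. Roy. Soc. London Ser. A \textbf{252} (1960), 397--430.

\bibitem{P26} Q. Peng, \emph{Local well-posedness for the two-and-a-half-dimensional EMHD system with split fractional dissipation}, arXiv:2605.20845.

\bibitem{RY22} M. M. Rahman and K. Yamazaki, \emph{Remarks on the global regularity issue of the two-and-a-half-dimensional Hall-magnetohydrodynamics system}, Z. Angew. Math. Phys. \textbf{73} (2022), Paper No. 217.

\bibitem{RY23} M. M. Rahman and K. Yamazaki, \emph{Another remark on the global regularity issue of the Hall-magnetohydrodynamics system}, arXiv preprint (February 2023).

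\bibitem{SL03} R. Shvydkoy and Y. Latushkin, \emph{The essential spectrum of the linearized 2D Euler operator is a vertical band}, Contemp. Math. \textbf{327} (2003), 299--304.

\bibitem{T91} M. E. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Progress in Mathematics 100, Birkh\"auser, Boston, 1991.

\bibitem{YZ26} X. Yang and H. Zhu, \emph{Half strong ill-posedness of $2\frac12$D electron magnetohydrodynamics with fractional resistivity}, arXiv:2603.20477.

\bibitem{Z12} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, Providence, 2012.

\end{thebibliography}
\end{document}
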